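\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Bl}{\mathcal{S}}
\newcommand{\JJ}{\mathcal{J}_{(\lambda\mid\gamma)}}
\newcommand{\Db}{\mathbf{D}}
\newcommand{\Sym}{\mathbf{Sym}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\yy}{\mathsf{y}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\hD}{\widehat{D}}
\newcommand{\hI}{\widehat{I}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
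\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title[A McKay correspondence for partially-symmetric polynomials]{A Derived McKay Correspondence for Partially-Symmetric Macdonald Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Bridgeland--King--Reid--Haiman equivalence from Hilbert schemes of points in the plane to all parabolic flag Hilbert schemes $\mathrm{PFH}_{n+k,n}$. Blow up the plane at $k$ moving points of a line. The derived category of $\mathrm{PFH}_{n+k,n}$ is the category of $S_n$-equivariant complexes on the $n$th power of this surface, modulo the tensor ideal generated by the exterior squares of the $k$ exceptional objects. Summing over $n$ gives a symmetric monoidal category whose Grothendieck ring is the ring of partially-symmetric functions. The torus fixed points become the integral forms $\JJ$, evaluated at the strict transform of the line and at the exceptional curves.
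\end{abstract}

\maketitle

\section{Introduction}

Goodberry \cite{G} and Lapointe \cite{L} introduced a basis $\JJ$ of the ring $\Lambda\otimes\K[y_1,\dotsc,y_k]$ which contains both the symmetric and the nonsymmetric Macdonald polynomials. The Pieri rules of \cite{G} were developed in order to match this basis with the fixed points of the parabolic flag Hilbert schemes of Carlsson, Gorsky and Mellit \cite{CGM}. That matching was formulated by Goodberry and Orr \cite{GO} and proved by Bechtloff Weising and Orr \cite{BWO}. It uses an isomorphism $\Phi$ from equivariant $K$-theory to $\Lambda\otimes\K[y_1,\dotsc,y_k]$ which is defined as an intertwiner for the Carlsson--Mellit algebra.

For $k=0$ much more is true. By \cite{BKR,H1,H2}, the derived category of $\Hilb^n(\C^2)$ is equivalent to that of $S_n$-equivariant sheaves on $(\C^2)^n$. This explains why symmetric functions appear: they are Frobenius characters, and their product is induction. For $k>0$, Goodberry and Orr point out that no geometric construction of $\Phi$ is known \cite[\S 1]{GO}.

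We prove the corresponding equivalence for every $k$. Let $\Bl_k\to\C^k$ be the family of surfaces obtained by blowing up $k$ successive points along a line, and let $E_1,\dotsc,E_k$ be the objects $\OO(-1)$ on the exceptional curves. Theorem \ref{main} is an equivalence
\[
\bigoplus_{n\ge0}\Db(\mathrm{PFH}_{n+k,n})\;\simeq\;\Big(\bigoplus_{n\ge0}\Db_{S_n}(\Bl_k^n)\Big)\Big/\big(\wedge^2E_1,\dotsc,\wedge^2E_k\big).
\]
Each exceptional curve contributes an alphabet of symmetric functions to the right side, and the relation $\wedge^2E_j=0$ reduces that alphabet to one variable. These are the nonsymmetric variables. In Theorem \ref{fixedpoints} we show that, up to a normalizing factor, the class of a fixed point is
\[
\JJ\big([\OO_{D_k}]\;\big|\;[E_k],\dotsc,[E_1];\,q^{-1},t\big),
\]
where $D_k$ is the strict transform of the line. The plethystic substitution and the twist by $T_{w_0}$ that occur in \cite{GO} are absent from this formula.

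The closest earlier results concern semiorthogonal decompositions. Belmans and Krug \cite{BK} and Jiang and Leung \cite{JL} decompose the derived category of the nested Hilbert scheme, which is essentially the case $k=1$. Koseki \cite{Ko} decomposes that of the Hilbert scheme of a blow-up, using the flips of Nakajima and Yoshioka \cite{NY}. Such decompositions list the components of a category but do not say how they are glued. We use the same flips, with a flag added. The main new step is that they commute with Hecke operators, which allows us to compute the kernel of their composite. The relations needed for this are set up in Sections \ref{chains} and \ref{multiplication} and proved in the appendix. Several of them lift $K$-theoretic relations from \cite{CGM}, and the braid relation extends one of Riche \cite{R}. Section \ref{blowup} treats one blow-up, Section \ref{correspondence} proves the equivalence, and Section \ref{fixed} computes the fixed points.

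We do not prove any positivity statement here. See \cite{L} for the positivity conjecture, and \cite{CO} for a combinatorial formula for the fixed point classes.

\section{Partially-symmetric Macdonald polynomials and Hilbert schemes}

\subsection{Partially-symmetric Macdonald polynomials}
Let $\K=\mathbb{Q}(q,t)$ and let $\Lambda$ be the ring of symmetric functions in $X$ over $\K$. For a partition $\lambda$ and $\gamma\in\mathbb{Z}_{\ge0}^k$, the polynomial $P_{(\lambda\mid\gamma)}$ is the normalized Hecke symmetrization of the nonsymmetric Macdonald polynomial indexed by $(\lambda\mid\gamma)$ over all but the last $k$ variables. We write
\[
\JJ(X\mid y_1,\dotsc,y_k;q,t)\in V_k:=\Lambda\otimes\K[y_1,\dotsc,y_k]
\]
for the stable limit of its integral form \cite[\S3]{G}. It is homogeneous of degree $|\lambda|+|\gamma|$. If $\kappa$ is the decreasing rearrangement of $(\lambda,\gamma)$, put $n(\lambda\mid\gamma)=\sum_i(i-1)\kappa_i$.

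\subsection{Parabolic flag Hilbert schemes}
We work over $\C$. The bounded derived category of coherent sheaves is $\Db(-)$, and all functors are derived. A \emph{surface} over a smooth quasi-projective variety $B$ is a smooth quasi-projective morphism $S\to B$ with connected two-dimensional fibers. A \emph{curve} is a closed divisor $D\subset S$ which is smooth over $B$. Products and Hilbert schemes are taken relative to $B$. Define
\[
P_{n,k}(S)=\{\OO_S\supseteq I_0\supset I_1\supset\dotsb\supset I_k\supset I_0(-D)\ \mid\ I_j\text{ has colength }n+j\}.
\]
The supports of the quotients $I_{j-1}/I_j$ define a map $P_{n,k}(S)\to D^k$. There are morphisms
\[
\pi:P_{n,k+1}(S)\to P_{n,k}(S)\times D,\qquad \rho:P_{n,k+1}(S)\to P_{n+1,k}(S).
\]
The first forgets $I_{k+1}$ and records the support of $I_k/I_{k+1}$, and the second forgets $I_0$. For $M\in\Db(P_{n,k}(S))$ we abbreviate $\pi^*(M\boxtimes\OO_D)$ to $\pi^*M$.

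For $S=\C^2$ and $D=\{z_2=0\}$ we write $P_{n,k}$. This is the variety $\mathrm{PFH}_{n+k,n}$ of \cite{CGM}. The torus $\mathbb{T}=(\C^*)^2$ acts on it, with $z_1$ and $z_2$ of weights $t$ and $q$. Following \cite{GO}, a fixed point is written $I_{\mu,w}$, where $\mu$ is the diagram of $I_k$ and $w_i$ is the weight of the marked box $I_{k-i}/I_{k-i+1}$. It corresponds to the pair $(\lambda\mid\gamma)$ in which $\gamma_i$ is the exponent of $q$ in $w_i$, and $\lambda$ lists the heights, in the direction of $z_2$, of the columns of $\mu$ without a marked box.

\subsection{Symmetric powers}
For a surface $S\to B$, let
\[
\Sym(S)=\bigoplus_{n\ge0}\Db_{S_n}(S^n),\qquad M*N=\Ind_{S_m\times S_n}^{S_{m+n}}(M\boxtimes N).
\]
This is a symmetric monoidal category. For $A\in\Db(S)$ and a partition $\nu$ of $a$, let $\mathbb{S}_\nu A$ be $A^{\boxtimes a}$ tensored with the irreducible representation $\nu$, and put $\wedge^2A=\mathbb{S}_{(1,1)}A$. The power $A^{*a}$ is a sum of objects $\mathbb{S}_\nu A$, in which $\nu=(a)$ occurs once. Each $\mathbb{S}_\nu A$ with $\nu\ne(a)$ is a summand of $\wedge^2A*A^{*(a-2)}$.

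Let $X_n\subset\Hilb^n(S)\times S^n$ be the isospectral Hilbert scheme. Define $\beta(M)$ by pulling $M$ back to $X_n$, pushing forward to $\Hilb^n(S)$, and taking $S_n$-invariants.

\begin{thm}[\cite{BKR,H1,H2}; see \cite{Kr} for this form]\label{BKRH}
The functor $\beta:\Db_{S_n}(S^n)\to\Db(\Hilb^n(S))$ is an equivalence.
\end{thm}

The theorem is usually stated with $B$ a point. It extends to families because $X_n$ is flat over $B$, so that being an equivalence can be tested on fibers. In \cite[\S3]{H1} it is also shown that the pullback of $X_n$ to the nested Hilbert scheme $\Hilb^{n,n+1}(S)$ maps to $X_{n+1}$, and that the derived direct image of its structure sheaf is $\OO_{X_{n+1}}$. Since $P_{n,1}(S)$ is the divisor in $\Hilb^{n,n+1}(S)$ where the added point lies on $D$, the projection formula gives
\begin{equation}\label{hecke}
\beta(M*A)\cong\rho_*\pi^*(\beta(M)\boxtimes A),\qquad A\in\Db(D).
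\end{equation}

\subsection{Iterated blow-ups}
Let $\Bl_0=\C^2$ and $D_0=D=\{z_2=0\}$. Suppose that we have a surface $\Bl_{j-1}\to D^{j-1}$ with a curve $D_{j-1}\cong D\times D^{j-1}$. After base change to $D^j$, the last coordinate gives a section $p_j$ of this curve. Let
\[
b:\Bl_j\to\Bl_{j-1}\times D
\]
be the blow-up of $p_j$, and let $D_j$ be the strict transform of the curve. Define $E_j$ by
\begin{equation}\label{Edef}
0\to E_j\to b^*\OO_{D_{j-1}}\to\OO_{D_j}\to0.
\end{equation}
It is a line bundle on the exceptional divisor, of degree $-1$ on each fiber. We also write $E_j$ for its pullback to $\Bl_k$, and $b^*$ for pullback along powers of $b$.

\begin{dfn}
Let $\NN_k\subset\Sym(\Bl_k)$ be the thick subcategory generated by the objects $\wedge^2E_j*M$, for $1\le j\le k$ and $M\in\Sym(\Bl_k)$.
\end{dfn}

\begin{thm}\label{main}
There is a $\mathbb{T}$-equivariant, degree-preserving Fourier--Mukai functor
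\[
\Psi_k:\Sym(\Bl_k)\to\bigoplus_{n\ge0}\Db(P_{n,k})
\]
over $D^k$ which has a fully faithful left adjoint and whose kernel is $\NN_k$. It therefore induces an equivalence
\[
\Sym(\Bl_k)/\NN_k\simeq\bigoplus_{n\ge0}\Db(P_{n,k}).
\]
In particular, the right side is a symmetric monoidal category.
\end{thm}

The functor is defined in \eqref{Psidef}. The $\mathbb{T}$-equivariant Grothendieck ring of $\Sym(\Bl_k)$ is the free $\lambda$-ring on $[\OO],[E_1],\dotsc,[E_k]$, in which $[\mathbb{S}_\nu A]$ is the plethystic evaluation of the Schur function $s_\nu$ at $[A]$. Put
\[
\eta_j=[E_j],\qquad\delta_k=[\OO_{D_k}]=(1-q)[\OO]-\eta_1-\dotsb-\eta_k.
\]

\begin{thm}\label{fixedpoints}
The map $f\mapsto\Psi_k\big(f(\delta_k\mid\eta_k,\dotsc,\eta_1)\big)$ is an isomorphism from $V_k$ to $\bigoplus_nK_{\mathbb{T}}(P_{n,k})\otimes\K$. If $I_{\mu,w}$ corresponds to $(\lambda\mid\gamma)$, then
\[
[I_{\mu,w}]=(1-t)^k\,t^{-n(\lambda\mid\gamma)}\,\Psi_k\big(\JJ(\delta_k\mid\eta_k,\dotsc,\eta_1;\,q^{-1},t)\big).
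\]
\end{thm}

\section{Chains of ideals}\label{chains}

\subsection{Setup and notation}
Fix a surface $S\to B$, a curve $D$, and a section $p$ of $D$. A \emph{chain} is a sequence of ideals of finite colength
\[
I_0\supseteq I_1\supseteq\dotsb\supseteq I_r,\qquad I_r\supset I_0(-D).
\]
Its \emph{pieces} are the torsion sheaves $I_{i-1}/I_i$ on $D$, followed by the rank one sheaf $G=I_r/I_0(-D)$. We continue the chain periodically by $I_{i+r+1}=I_i(-D)$, so that $G$ is followed by a twist of the first piece. For any $0\le i\le r$, a chain is the same thing as the ideal $I_i$ together with a filtration of $I_i|_D$.

A piece of length one is called a \emph{point} and is denoted $s$ or $s'$. A piece which is required to be isomorphic to $\OO_p^{\oplus d}$ is called a \emph{block} and is denoted $K_d$. There will be at most one block. A word such as $(K_d,G,s)$ lists some consecutive pieces of a chain, with larger ideals on the left.

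\begin{lem}\label{versal}
The moduli scheme of chains with prescribed colengths and block is smooth over $B$. Its pieces other than the block form a versal family. That is, the Kodaira--Spencer map from the relative tangent space to $\bigoplus_{A,c}\Ext^1_{\OO_{D,c}}(A,A)$ is surjective, where $A$ runs over these pieces and $c$ over the points of $D$.
\end{lem}

\begin{proof}
Near $c$, the ideal $I_0$ is the cokernel of a Hilbert--Burch matrix, and every deformation of this matrix gives a deformation of $I_0$. The restriction of the matrix to $D$ presents $I_0|_D$. Hence the Hilbert scheme is formally smooth over the local deformation functor of $I_0|_D$. By base change, the scheme of chains is formally smooth over that of the filtered sheaf. A filtered module over a discrete valuation ring has a block triangular presentation matrix whose diagonal blocks present the pieces. Its deformations are given by arbitrary deformations of the triangular matrix, except that the diagonal block for $K_d$ is held fixed. Both claims follow.
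\end{proof}

\subsection{Moves}
A scheme $Z$ with maps to $Y$ and $Y'$, proper over $Y'$, defines a functor $\Db(Y)\to\Db(Y')$ by pullback and pushforward. We use five such functors between spaces of chains, and call them \emph{moves}:
\begin{align*}
\pi^*&:(G)\to(s,G), & F&:(s,s')\to(s',s)\quad\text{or}\quad(K_d,s)\to(s,K_d),\\
\rho_*&:(G,s)\to(G), & \varphi_0&:(G,s)\to(s,G),\\
&& \Omega&:(K_d,G)\to(G,K_{d-1}).
\end{align*}
As before, $\pi$ forgets the last ideal and $\rho$ forgets the first. For the other three moves, $Z$ parametrizes pairs of periodic chains which agree except for the term between the two indicated pieces, and in which each labelled point has the same support. These functors are linear over $B$ and over the positions of the labelled points.

\begin{lem}\label{flops}
The correspondences defining the moves are smooth over $B$. The functor $F$ is an equivalence, and $\Omega$ has a fully faithful left adjoint.
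\end{lem}

\begin{proof}
Merge the two indicated pieces into one piece $\QQ$, which is versal by Lemma \ref{versal}. Let $z$ be a local coordinate on $D$ vanishing at $p$.

First consider $F$. The case of two points is the case $d=1$, with the position of one point added to the base. Multiplication by $z$ is a generic endomorphism of the $(d+1)$-dimensional space $\QQ$. The two spaces of chains are therefore smooth pullbacks of the total spaces of $\OO(-1)^{d+1}$ over $\PP(\QQ)$ and over $\PP(\QQ^*)$. The correspondence is their common blow-up, along the locus $\QQ\cong\OO_p^{\oplus(d+1)}$. This is a standard flop, so $F$ is an equivalence by \cite{BO}.

For $\Omega$ and $\varphi_0$, the sheaf $\QQ|_p$ is the cokernel of a generic $a\times(a-1)$ matrix $\sigma$. The correspondence chooses a subspace of $\ker\sigma$ and a quotient of $\operatorname{coker}\sigma$. It is a smooth pullback of a vector bundle over a product of two Grassmannians. For $\Omega$ the subspace and the quotient have dimensions $d-1$ and $d$, so the two spaces of chains are the two Springer resolutions of one determinantal variety. The functor $\Omega'$ defined by their fiber product, from the $(G,K_{d-1})$ side to the $(K_d,G)$ side, is fully faithful \cite{BLV}. The left adjoint of $\Omega$ is $A\mapsto\Omega'(A^\vee)^\vee$.
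\end{proof}

Let $L_s$ be the line bundle whose fiber is the piece $s$. We define a twist of $\varphi_0$ by
\[
\varphi(A)=L_s^{-1}\otimes\varphi_0(L_s\otimes A).
\]

\begin{prop}\label{relations}
Moves which involve disjoint sets of pieces commute. We also have the following isomorphisms of Fourier--Mukai kernels, where the starting word is shown on the right:
\begin{align}
\Omega F\pi^*&\cong\pi^*\Omega &&(K_d,G),\label{R1}\\
\rho_*F\Omega&\cong\Omega\rho_* &&(K_d,G,s),\label{R2}\\
F\varphi_0\pi^*&\cong\pi^*\varphi_0 &&(G,s),\label{R3}\\
\rho_*\varphi_0F&\cong\varphi_0\rho_* &&(G,s',s),\label{R4}\\
F_1F_2F_1&\cong F_2F_1F_2 &&(K_d,s,s')\text{ or }(s'',s,s').\label{R5}
\end{align}
Here $F_i$ exchanges the pieces in positions $i$ and $i+1$. If $\OO(D)|_D$ is trivial, there is an exact triangle of kernels
\begin{equation}\label{R6}
\varphi\to\pi^*\rho_*\to\rho_*\pi^*\qquad\qquad(G,s).
\end{equation}
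\end{prop}

\begin{proof}
See the appendix.
\end{proof}

\section{Multiplication Rules}\label{multiplication}

In this section $S=\C^2$. We allow a product with any affine space of parameters, which we leave out of the notation, and we ignore the torus action. On $\bigoplus_n\Db(P_{n,k})$ define
\[
\ee=\rho_*F_1F_2\dotsm F_k\pi^*,\qquad\yy=\varphi F_1F_2\dotsm F_{k-1}\quad(k\ge1).
\]
Both functors raise $n$ by one and are linear over $D^k$. They play the roles of multiplication by $e_1[X]$ and by a nonsymmetric variable. The definition of $\ee$ makes sense on any surface.

\begin{lem}\label{sod}
For $k\ge1$, the functors $\yy^a\pi^*:\Db(P_{n-a,k-1}\times D)\to\Db(P_{n,k})$ are fully faithful, and
\[
\Db(P_{n,k})=\langle\operatorname{im}\yy^n\pi^*,\dotsc,\operatorname{im}\yy\pi^*,\operatorname{im}\pi^*\rangle.
\]
\end{lem}

\begin{proof}
On $P_{n,k-1}\times D$ the universal sheaf $G$ has rank one and homological dimension at most one. We have $\PP(G)=P_{n,k}$ and $\PP(\mathcal{E}xt^1(G,\OO))=P_{n-1,k}$, and both have the expected dimension by Lemma \ref{versal}. The projectivization formula \cite{JL} says that $\varphi_0$ and $\pi^*$ are fully faithful and that $\Db(\PP(G))=\langle\operatorname{im}\varphi_0,\OO(1)\otimes\operatorname{im}\pi^*\rangle$. Tensoring with $\OO(-1)=L_s^{-1}$ gives $\langle\operatorname{im}\varphi,\operatorname{im}\pi^*\rangle$. Since the $F_i$ are equivalences, $\operatorname{im}\varphi=\operatorname{im}\yy$. Now use induction on $n$.
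\end{proof}

\begin{lem}\label{commute}
We have $\yy\ee\cong\ee\yy$, and there is an exact triangle $\yy\pi^*\to\pi^*\ee\to\ee\pi^*$ of functors on $\Db(P_{n,k-1}\times D)$.
\end{lem}

\begin{proof}
Consider the exchange $(s',s)\to(s,s')$, with merged piece $\QQ$. The point $s$ is a subsheaf of $\QQ$ before the exchange and a quotient after it. Multiplication by $z-z(s')$ induces a map from this quotient to this subsheaf, which vanishes exactly on the exceptional divisor $Z_0$ of the correspondence $Z$. So $L_s^{-1}FL_s$ has kernel $\OO_Z(Z_0)$. This is the relative canonical bundle of the blow-up, which is the kernel of $F^{-1}$. Conjugating \eqref{R3} and \eqref{R4} by $L_s$ now gives
\[
\varphi\pi^*\cong F_k\pi^*\varphi,\qquad\varphi\rho_*F_1\cong\rho_*\varphi.
\]
By \eqref{R5}, $(F_2\dotsm F_k)(F_1\dotsm F_k)\cong(F_1\dotsm F_k)(F_1\dotsm F_{k-1})$. Commuting disjoint moves as needed, we find
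\begin{align*}
\yy\ee&\cong\varphi\rho_*(F_2\dotsm F_k)(F_1\dotsm F_k)\pi^*\\
&\cong\rho_*\varphi(F_2\dotsm F_k)\pi^*(F_1\dotsm F_{k-1})\\
&\cong\rho_*(F_1\dotsm F_{k-1})\varphi\pi^*(F_1\dotsm F_{k-1})\\
&\cong\rho_*(F_1\dotsm F_k)\pi^*\varphi(F_1\dotsm F_{k-1})=\ee\yy.
\end{align*}

For the triangle, precompose \eqref{R6} with $F_1\dotsm F_{k-1}\pi^*$. The first two terms become $\yy\pi^*$ and $\pi^*\ee$. The third becomes $\rho_*F_1\dotsm F_{k-1}\pi^*\pi^*$. This is $\ee\pi^*$, because $F_k$ is linear over $P_{n,k-1}$ and sends $\OO$ to $\OO$. So far this is a triangle of kernels on $P_{n,k-1}\times P_{n+1,k}$. The three functors in the statement are linear over the position of the last point, so they are given by these same kernels.
\end{proof}

Let $\FF_a\subset\Db(P_{n,k})$ be generated by the images of $\yy^c\pi^*$ for $c\le a$. Applying Lemma \ref{commute} repeatedly gives the only consequence that we need:
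\begin{equation}\label{leading}
\ee^a\pi^*M\in\FF_a,\qquad\ee^a\pi^*M\cong\yy^a\pi^*M[a]\quad\text{in }\FF_a/\FF_{a-1}.
\end{equation}

\section{A single blow-up}\label{blowup}

\subsection{Wall-crossing}
Let $S$, $D$ and $p$ be as in Section \ref{chains}. Let $b:\hS\to S$ be the blow-up of $p$, with exceptional divisor $C$, and let $\hD$ be the strict transform of $D$. Let $Y^d_{n,l}$ be the space of chains with pieces
\[
(K_d,s_1,\dotsc,s_l,G)
\]
in which $I_0$ has colength $n+\binom d2$. Thus $Y^0_{n,l}=P_{n,l}(S)$, and $Y^1_{n,l}$ is the part of $P_{n,l+1}(S)$ where the first point is $p$. The spaces $Y^d_{n,0}$ are those of \cite{NY}, and do not depend on $D$. Define
\[
W_d=\Omega F_l\dotsm F_1:\Db(Y^d_{n,l})\to\Db(Y^{d-1}_{n,l}).
\]
This functor moves the block past all the points and then past $G$, which returns it to the first position with its size reduced by one.

\begin{lem}\label{stable}
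For $d>n+l+1$ there are isomorphisms $P_{n,l}(\hS)\cong Y^d_{n,l}$ under which $W_d$ is the identity. For large $d$, the functor $\pi^*$ and the exchanges of points on $P_{n,l}(\hS)$ become the same moves on $Y^d_{n,l}$, and $\rho_*$ becomes $\rho_*F_1$.
\end{lem}

\begin{proof}
The case $l=0$ is due to \cite{NY}. We recall the argument. For $\hI$ of colength $n$ and $j\ge n-1$, the map $b_*\OO(-jC)\to b_*(\OO/\hI)(-jC)$ is surjective. So $R^1b_*\hI(-jC)=0$, and $b_*\hI(-jC)$ is an ideal of colength $n+\binom{j+1}2$, compatibly with base change. For $d\ge n$ we obtain a morphism $\Hilb^n(\hS)\to Y^d_{n,0}$ by
\begin{equation}\label{NYmap}
I_0=b_*\hI(-(d-1)C),\qquad I_1=b_*\hI(-dC).
\end{equation}
It is proper, since both spaces are proper over a symmetric power of $S$. For $d>n$, Castelnuovo--Mumford regularity gives $I_0\OO_{\hS}=\hI(-(d-1)C)$, so it is a closed immersion. Both spaces are smooth of relative dimension $2n$. The fibers of $Y^d_{n,0}$ over $B$ are connected by induction on $d$, because $Y^d_{n,0}$ and $Y^{d-1}_{n,0}$ map properly, with connected fibers, onto the same subvariety of a Hilbert scheme. So the morphism is an isomorphism.

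Since $b^*D=\hD+C$, we have $I_1/I_0(-D)\cong\hI(-dC)|_{\hD}$. Flags of torsion quotients of these two sheaves correspond. This gives the isomorphism for general $l$, with $I_{j+1}=b_*\hI_j(-dC)$.

An ideal which needs more than $d$ generators at $p$ lies in $\mathfrak m_p^d$, by Hilbert--Burch, so its colength is at least $\binom d2+d$. As the block moves past the points, the ideal just above it has colength at most $\binom d2+n+l$. For $d>n+l$ it follows that every correspondence in $W_d$ is the graph of an isomorphism. These isomorphisms are compatible with the identifications above on the dense set of chains supported away from $C$, and hence everywhere. The same argument identifies $\rho_*$ with $\rho_*F_1$.
\end{proof}

\begin{dfn}
Let $R=W_2W_3\dotsm W_d:\Db(P_{n,l}(\hS))\to\Db(Y^1_{n,l})$, for any large $d$.
\end{dfn}

By Lemma \ref{flops}, $R$ has a fully faithful left adjoint. For $A\in\Db(D)$, define a functor on $\bigoplus_n\Db(Y^d_{n,l})$ by
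\[
\ee_A=\rho_*F_1\dotsm F_{l+1}\pi^*(-\boxtimes A).
\]
For $A=\OO_D$ this is the functor $\ee$ of $S$ when $d\le1$, and the functor $\ee$ of $\hS$ when $d$ is large.

\begin{prop}\label{Wcommutes}
For $d\ge1$, the functor $W_d$ commutes with $\pi^*$ and with $\ee_A$. In particular, $R\pi^*\cong\pi^*R$ and $R\ee\cong\ee R$.
\end{prop}

\begin{proof}
Using \eqref{R1} and \eqref{R2}, we have
\begin{gather*}
W_d\pi^*=\Omega F_{l+1}F_l\dotsm F_1\pi^*\cong\Omega F_{l+1}\pi^*F_l\dotsm F_1\cong\pi^*W_d,\\
(\rho_*F_1)W_d\cong\Omega\rho_*F_l\dotsm F_2F_1\cong\Omega F_{l-1}\dotsm F_1(\rho_*F_1)=W_d(\rho_*F_1).
\end{gather*}
By \eqref{R5}, $W_d$ also commutes with the exchange of any two adjacent points. The functor $\ee_A$ is a composite of functors of these three kinds.
\end{proof}

\subsection{Compatibility with the McKay correspondence}
We now take $l=0$, so that $R$ is independent of $D$. The freedom to change $D$ is what makes the next proof work. Let $E$ be a line bundle on $C$ of degree $-1$ on the fibers.

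\begin{prop}\label{oneblowup}
We have $R\beta(\wedge^2E*M)=0$ for all $M\in\Sym(\hS)$. We also have $R\beta b^*\cong\pi^*\beta$ as functors on $\Sym(S)$, where $\pi:Y^1_{n,0}\to\Hilb^n(S)$ is the projection.
\end{prop}

\begin{proof}
All the correspondences involved are flat over $B$. So for statements about objects supported in one fiber, we may assume that $B$ is a point. By Bertini's theorem, every $x\in\hS$ lies on the strict transform of some smooth curve $D$ through $p$. Choose such a curve for each $x$, and let $\ee_x$ be the corresponding functor $\ee_{\OO_x}$. By \eqref{hecke} and Proposition \ref{Wcommutes},
\begin{equation}\label{points}
R\beta(M*\OO_{x_1}*\dotsm*\OO_{x_m})\cong\ee_{x_m}\dotsm\ee_{x_1}R\beta(M).
\end{equation}

\underline{\textbf{Step 1:}} We show that $R\beta(\wedge^2E)=0$. Let $L=\OO(-C)$. The sheaf $\wedge^2\OO_C$ has the resolution
\[
L\boxtimes L\to L*\OO\to\wedge^2\OO.
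\]
Let $L^{(2)}=\beta(L\boxtimes L)$, and let $L^{[2]}$ be the rank two tautological bundle. Then $\beta$ sends the resolution to $L^{(2)}\to L^{[2]}\to\det\OO^{[2]}$. Since $L^{[2]}=L^{(2)}\otimes(L^{-1})^{[2]}$, this is a twisted Koszul complex for the section of $(L^{-1})^{[2]}$ which cuts out $\Hilb^2(C)=\PP^2$. So $\beta(\wedge^2\OO_C)=\det\OO^{[2]}|_{\PP^2}=\OO_{\PP^2}(-1)$. Twisting by $\OO(C)^{(2)}$ gives $\beta(\wedge^2E)=\OO_{\PP^2}(-2)$.

For $n=2$, the functors $W_d$ with $d>2$ come from isomorphisms, so $R=W_2$. By \eqref{NYmap}, our $\PP^2$ is the fiber of $Y^2_{2,0}$ over $I_0=\mathfrak m_p^2$. The correspondence for $W_2$ is the blow-up of this plane, whose normal bundle is $\OO(-1)^2$. Its exceptional divisor $\PP^2\times\PP^1$ is contracted to $\PP^1$ in $Y^1_{2,0}$. The derived pullback of $\OO_{\PP^2}(-2)$ has cohomology sheaves $\OO(-2,0)$ and $\OO(-1,-1)$. Both are acyclic along $\PP^2$, so the pushforward vanishes.

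\underline{\textbf{Step 2:}} By Step 1 and \eqref{points}, the Fourier--Mukai functor $M\mapsto R\beta(\wedge^2E*M)$ kills every product of points. All derived fibers of its kernel vanish, so the functor is zero. This proves the first claim.

\underline{\textbf{Step 3:}} Note that $W_1=\pi_*$, and consider
\[
\Gamma=\beta^{-1}\pi_*R\beta:\Db_{S_n}(\hS^n)\to\Db_{S_n}(S^n).
\]
It has an $S_n\times S_n$-equivariant kernel $\mathcal K$ on $\hS^n\times S^n$. By \eqref{hecke} and Proposition \ref{Wcommutes}, the derived fiber of $\mathcal K$ over $(x_1,\dotsc,x_n)\in\hS^n$ is
\[
\Gamma(\OO_{x_1}*\dotsm*\OO_{x_n})\cong\OO_{b(x_1)}*\dotsm*\OO_{b(x_n)}.
\]
This is a sheaf, so $\mathcal K$ is a sheaf which is flat over $\hS^n$ \cite[Lemma 3.31]{Hu}. Its support is the union of the graphs of the maps $u\circ b^n$ for $u\in S_n$. Thus $\mathcal K$ is a finite locally free module over $\OO_{\hS^n}$. The same is true of the kernel $\mathcal K_0$ of $b_*$, which is the direct sum of the structure sheaves of these graphs.

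Let $U\subset\hS^n$ be the open set where the points $b(x_i)$ are distinct. On the image of $U$ in $Y^d_{n,0}$, the colength of $I_0$ at $p$ is at most $\binom d2+1$. For $d\ge2$, the ideal $I_0$ then needs at most $d$ generators at $p$, so the correspondence for $W_d$ is a graph there. Hence over $U$ the functor $\pi_*R$ is the pushforward along the map which sends $\{x_i\}$ to $\{b(x_i)\}$. This gives an equivariant isomorphism $\mathcal K|_U\cong\mathcal K_0|_U$. The complement of $U$ has codimension at least two, so the isomorphism extends. Therefore $\Gamma\cong b_*$, that is, $\pi_*R\beta\cong\beta b_*$.

Taking left adjoints gives $(R\beta)^L\pi^*\beta\cong b^*$. Since $(R\beta)^L$ is fully faithful, applying $R\beta$ proves the second claim.
\end{proof}

\section{The correspondence}\label{correspondence}

Apply Section \ref{blowup} to the surface $\Bl_{j-1}\times D$ over $D^j$, with the section $p_j$. Its blow-up is $\Bl_j$, and $Y^1_{n,l}=P_{n,l+1}(\Bl_{j-1})$. We obtain functors
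\[
R_j:\Db(P_{n,l}(\Bl_j))\to\Db(P_{n,l+1}(\Bl_{j-1})),
\]
each of which trades one blow-up for one step of the flag. Define
\begin{equation}\label{Psidef}
\Psi_k=R_1R_2\dotsm R_k\,\beta:\Db_{S_n}(\Bl_k^n)\to\Db(P_{n,k}).
\end{equation}
This functor is $\mathbb{T}$-equivariant, is linear over $D^k$, and has a fully faithful left adjoint. By \eqref{hecke} and Propositions \ref{Wcommutes} and \ref{oneblowup}, we have $\mathbb{T}$-equivariant isomorphisms
\begin{equation}\label{rules}
\Psi_k(M*\OO_{D_k})\cong\ee\Psi_k(M),\qquad\Psi_kb^*\cong\pi^*\Psi_{k-1},\qquad\Psi_k(\wedge^2E_k*M)=0.
\end{equation}
In the middle formula, $\Psi_{k-1}$ is taken with one extra parameter $p_k\in D$.

\begin{proof}[Proof of Theorem \ref{main}]
It remains to show that $\ker\Psi_k=\NN_k$. We use induction on $k$, allowing an affine space of parameters as in Section \ref{multiplication}. The case $k=0$ is Theorem \ref{BKRH}.

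By Orlov's blow-up formula, $\Db(\Bl_k)=\langle E_k\otimes\Db(D^k),\,b^*\Db(\Bl_{k-1}\times D)\rangle$. Taking the $n$th power and passing to equivariant objects \cite{Ela} gives
\[
\Db_{S_n}(\Bl_k^n)=\langle\CC_n,\dotsc,\CC_1,\CC_0\rangle,
\]
where $\CC_a$ consists of the objects
\begin{equation}\label{components}
\bigoplus_{|\nu|=a}b^*M_\nu*\mathbb{S}_\nu E_k,\qquad M_\nu\in\Sym(\Bl_{k-1}\times D)\text{ of degree }n-a.
\end{equation}
Write $\CC_{\le a}=\langle\CC_a,\dotsc,\CC_0\rangle$. By \eqref{Edef}, the object $b^*M*\OO_{D_k}^{*a}$ lies in $\CC_{\le a}$, and it is isomorphic to $b^*M*E_k^{*a}[a]$ modulo $\CC_{\le a-1}$. By \eqref{rules},
\begin{equation}\label{generators}
\Psi_k(b^*M*\OO_{D_k}^{*a})\cong\ee^a\pi^*\Psi_{k-1}(M).
\end{equation}
It follows from \eqref{leading} and induction on $a$ that $\Psi_k(\CC_{\le a})\subset\FF_a$, and that
\begin{equation}\label{graded}
\Psi_k(b^*M*E_k^{*a})\cong\yy^a\pi^*\Psi_{k-1}(M)\quad\text{in }\FF_a/\FF_{a-1}.
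\end{equation}

We first show that $\Psi_k(\wedge^2E_j*N)=0$ for all $j$ and $N$. For $j=k$ this is part of \eqref{rules}. For $j<k$ we may take $N=b^*M*\OO_{D_k}^{*a}$, since these objects generate $\Sym(\Bl_k)$ as a thick subcategory. Then \eqref{generators} gives $\ee^a\pi^*\Psi_{k-1}(\wedge^2E_j*M)$, which is zero by induction on $k$. So $\NN_k\subset\ker\Psi_k$.

Conversely, let $A\in\CC_{\le a}$ satisfy $\Psi_k(A)=0$. We show that $A\in\NN_k$ by induction on $a$. There is a triangle $A'\to A\to A''$ with $A'\in\CC_{\le a-1}$ and with $A''$ of the form \eqref{components}. Then $\Psi_k(A'')\cong\Psi_k(A')[1]$ lies in $\FF_{a-1}$. The summands of $A''$ with $\nu\ne(a)$ lie in $\NN_k$. Putting $M=M_{(a)}$, we get
\[
\Psi_k(A'')\cong\Psi_k(b^*M*\mathbb{S}_{(a)}E_k)\cong\Psi_k(b^*M*E_k^{*a}).
\]
By \eqref{graded}, $\yy^a\pi^*\Psi_{k-1}(M)$ lies in $\FF_{a-1}$, and Lemma \ref{sod} then forces $\Psi_{k-1}(M)=0$. By induction on $k$ we have $M\in\NN_{k-1}$, and so $A''\in\NN_k$. Hence $\Psi_k(A')=0$, and $A'\in\NN_k$ by induction on $a$. Therefore $A\in\NN_k$.
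\end{proof}

\section{Fixed points}\label{fixed}

\subsection{The Carlsson--Gorsky--Mellit isomorphism}
We recall the results we need in the conventions of \cite[\S\S3--4]{GO}. Let $U_k=\bigoplus_nK_{\mathbb{T}}(P_{n,k})\otimes\K$. The operators of \cite{CGM} on $U_k$ are $\dd_-=\rho_*$, $\dd_+=t^k(t-1)\pi^*$, and
\begin{equation}\label{Tformula}
\TT_i[I_{\mu,w}]=\frac{(t-1)w_{i+1}}{w_i-w_{i+1}}[I_{\mu,w}]+\frac{w_i-tw_{i+1}}{w_i-w_{i+1}}[I_{\mu,s_iw}].
\end{equation}
In the fixed point basis,
\begin{equation}\label{dformula}
\dd_+[I_{\mu,w}]=-t^k\sum_xx\,d_{\mu+x,\mu}\prod_{i=1}^k\frac{x-qw_i}{x-qtw_i}\,[I_{\mu+x,xw}].
\end{equation}
Here $x$ runs over the weights of the addable boxes of $\mu$. The Pieri coefficient $d_{\mu+x,\mu}$ is an explicit product, which is multiplied by $x$ when $q$ and $t$ are inverted.

On $V_k$, put $\iota f=f(X+(t-1)y_{k+1}\mid y_1,\dotsc,y_k)\in V_{k+1}$ and
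\[
\TT_i=\frac{(t-1)y_i}{y_{i+1}-y_i}+\frac{y_{i+1}-ty_i}{y_{i+1}-y_i}s_i,\qquad\dd_+=\TT_1\dotsm\TT_k\,\iota.
\]
The isomorphism $\Phi:U_k\to V_k$ of \cite{CGM} commutes with $\TT_i$ and $\dd_+$, and it carries $\dd_-\TT_k^{-1}\dotsm\TT_1^{-1}\dd_+$ to multiplication by $e_1[X]$. Let $H_{\mu,w}$ be $[I_{\mu,w}]$ multiplied by $(-1)^{|\mu|}$ and by the product of the weights of the boxes of $\mu$.

\begin{thm}[\cite{GO,BWO}]\label{BWO}
If $I_{\mu,w}$ corresponds to $(\lambda\mid\gamma)$ and $w_0\in S_k$ is the longest element, then
\[
\Phi(H_{\mu,w})=t^{n(\lambda\mid\gamma)}\,\TT_{w_0}\,\JJ\Big(\frac{X}{1-t^{-1}}\;\Big|\;ty_k,\dotsc,ty_1;\,q,t^{-1}\Big).
\]
\end{thm}

In \cite{GO} this is written with the operator $t^{-\ell(w_0)}w_0T_{w_0}$, where $T_i$ is the Demazure--Lusztig operator of \cite{G}. The form above follows from the homogeneity of $\JJ$, because inverting $t$ turns $t^{-1}w_0T_iw_0$ into $\TT_{k-i}$.

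\subsection{Comparison with $\Psi_k$}

\begin{lem}\label{FisT}
On $U_k$ we have $F_{k-i}=\TT_i$.
\end{lem}

\begin{proof}
The correspondence is the blow-up of the locus where the two points have the same support and the extension between them splits. These two equations have weights $t$ and $tw_{i+1}/w_i$. If $w_i=tw_{i+1}$, the fixed point lies outside this locus, and both operators fix its class. Otherwise two fixed points lie over it, which map to $I_{\mu,w}$ and $I_{\mu,s_iw}$. By localization, their coefficients in the pullback of $[I_{\mu,w}]$ are
\[
\frac{1-t}{1-w_i/w_{i+1}}\qquad\text{and}\qquad\frac{1-tw_{i+1}/w_i}{1-w_{i+1}/w_i}.
\]
These agree with \eqref{Tformula}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixedpoints}]
Call a map antilinear if it inverts $q$ and $t$ in scalars. Let $\vartheta$ be the antilinear automorphism of $U_k$ with $\vartheta[I_{\mu,w}]=H_{\mu,w}$. Inverting $q$ and $t$ in \eqref{Tformula} and \eqref{dformula} gives
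\[
\vartheta\TT_i=\TT_i^{-1}\vartheta,\qquad\vartheta\rho_*=\dd_-\vartheta,\qquad\vartheta\pi^*=\frac1{1-t^{-1}}\,\dd_+\vartheta.
\]
Define an antilinear isomorphism
\[
\Theta_k=(1-t^{-1})^k\,\TT_{w_0}^{-1}\,\Phi\,\vartheta:U_k\to V_k.
\]
The operator $\TT_{w_0}$ for $S_{k+1}$ is $\TT_1\dotsm\TT_k$ times the one for $S_k$, so $\dd_+\TT_{w_0}=\TT_{w_0}\iota$. With Lemma \ref{FisT}, this gives
\begin{equation}\label{Thetarules}
\Theta_{k+1}\pi^*=\iota\,\Theta_k,\qquad\Theta_k\ee=\frac{e_1[X]}{1-t^{-1}}\,\Theta_k.
\end{equation}

Over $\K$, the Grothendieck ring of $\Sym(\Bl_k)$ is the free $\lambda$-ring on $\delta_k,\eta_1,\dotsc,\eta_k$. Let $\varepsilon_k$ be the antilinear plethystic substitution from this ring to $V_k$ given by
\[
\delta_k\mapsto\frac X{1-t^{-1}},\qquad\eta_j\mapsto ty_j.
\]
We claim that $\Theta_k\Psi_k=\varepsilon_k$.

For $k=0$, the object $\beta^{-1}(\OO_{I_\mu})$ is the dual of the fiber of the Procesi bundle, placed at the origin. By \cite{H1}, its class is the modified Macdonald function of $I_\mu$ with $q$ and $t$ inverted, evaluated at $(1-q)(1-t)[\OO]=(1-t)\delta_0$. The map $\varepsilon_0$ sends this class to the modified Macdonald function itself, which is $\Theta_0[I_\mu]$. These classes form a basis, so the claim holds.

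Now let $k>0$. Both maps kill all multiples of $s_\nu[\eta_k]$ when $\nu$ has more than one row. Modulo these, the ring is spanned by the elements $\delta_k^a\cdot b^*m$. Since $b^*\delta_{k-1}=\delta_k+\eta_k$, we have $\varepsilon_kb^*=\iota\varepsilon_{k-1}$. By \eqref{generators}, \eqref{Thetarules} and induction,
\[
\Theta_k\Psi_k(\delta_k^a\cdot b^*m)=\Big(\frac{e_1[X]}{1-t^{-1}}\Big)^a\iota\,\varepsilon_{k-1}(m)=\varepsilon_k(\delta_k^a\cdot b^*m).
\]
This proves the claim. The first statement of the theorem follows, because $\Theta_k$ and $f\mapsto\varepsilon_k(f(\delta_k\mid\eta_k,\dotsc,\eta_1))$ are both bijective. Finally, Theorem \ref{BWO} gives
\begin{align*}
\Theta_k[I_{\mu,w}]&=(1-t^{-1})^k\,t^{n(\lambda\mid\gamma)}\,\JJ\Big(\frac X{1-t^{-1}}\;\Big|\;ty_k,\dotsc,ty_1;\,q,t^{-1}\Big)\\
&=\varepsilon_k\Big((1-t)^k\,t^{-n(\lambda\mid\gamma)}\,\JJ(\delta_k\mid\eta_k,\dotsc,\eta_1;\,q^{-1},t)\Big).\qedhere
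\end{align*}
\end{proof}

\begin{rem}
The identity $\Theta_k\Psi_k=\varepsilon_k$ recovers $\Phi$ from the functor $\Psi_k$. It also shows that the two Pieri rules of \cite{G}, for $e_1[X]$ and for $y_j$, compute the product of a fixed point with $\OO_{D_k}$ and with $E_{k+1-j}$ in the monoidal category of Theorem \ref{main}.
\end{rem}

\begin{ex}
We compute the case $n=k=1$ in two ways. Here $P_{1,1}=\Bl_1$ and $\Psi_1$ is the identity. There are two fixed points on the exceptional curve over $p_1=0$. The point $o_1$ lies on $D_1$ and corresponds to $(1\mid0)$, and the other point $o_2$ corresponds to $(\emptyset\mid1)$. We have
\[
\mathcal J_{(1\mid0)}=(1-t)e_1[X],\qquad\mathcal J_{(\emptyset\mid1)}=(1-t)e_1[X]+(1-qt)y_1,
\]
so Theorem \ref{fixedpoints} gives
\[
[o_1]=(1-t)^2\delta_1,\qquad[o_2]=(1-t)^2\delta_1+(1-t)(1-q^{-1}t)\eta_1.
\]
For the direct computation, $D_1$ is a plane whose two coordinates have weight $t$, which gives the first formula. The coordinate along the exceptional curve has weight $q/t$ at $o_1$ and $t/q$ at $o_2$. Since $E_1$ is the ideal of $D_1$ in the exceptional divisor, localization gives
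\[
(1-t)\eta_1=\frac{q/t}{1-q/t}[o_1]+\frac1{1-t/q}[o_2]=\frac{[o_2]-[o_1]}{1-q^{-1}t},
\]
which is the second formula.
\end{ex}

\appendix

\section{Proof of Proposition \ref{relations}}

\subsection{Setup}
If two moves involve disjoint pieces, the two orders of composition have the same fiber product of correspondences. By Lemma \ref{versal} it is transverse in both cases, so the moves commute. For \eqref{R1}--\eqref{R5} we use the following criterion.

\begin{lem}\label{criterion}
Let $Z$ and $Z'$ be the fiber products of the correspondences on the two sides of one of \eqref{R1}--\eqref{R5}. Suppose that both have rational singularities, and that in both the locus where the points and block involved have distinct supports is dense. Then the relation holds.
\end{lem}

\begin{proof}
On that locus the exchanges are isomorphisms, and the other moves take place independently at different points of $D$. So there the intersections are transverse, and $Z$ and $Z'$ are identified. By density, $Z$ and $Z'$ have the expected dimension. The two kernels are therefore the direct images of $\OO_Z$ and $\OO_{Z'}$. Choose a common resolution of $Z$ and $Z'$ over the product of the source and target. Both kernels equal the direct image of its structure sheaf.
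\end{proof}

The hypotheses are local in the smooth topology, and only need to be checked where supports collide. Merge all the pieces involved into one sheaf $\QQ$. Let $z$ be a local coordinate which vanishes at the block, or at $s$ if there is no block, and let $z=\tau$ be the position of the other point. Write $\QQ$ as the cokernel of a map $\sigma:V\to W$ of free modules. By Lemma \ref{versal}, we may assume that $\sigma$ ranges over all polynomial matrices in $z$ of some large degree. A torsion quotient of $\QQ$ is a lattice $W'\subset W$ with $\sigma V\subset W'$. A torsion subsheaf is a lattice $V'\supset V$ with $\sigma V'\subset W$. In particular, a subsheaf $\OO_p^{\oplus r}$ is an $r$-dimensional space $U$ of constant vectors with $\sigma U\subset zW$. Except in \eqref{R5}, we have $\operatorname{rk}W=a$ and $\operatorname{rk}V=a-1$.

\subsection{Relations \eqref{R1} and \eqref{R3}}
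Let $\mathfrak F$ be the variety of lattices $W'\subset W_1,W_2\subset W$ in which $W/W_1$ and $W_2/W'$ are isomorphic to $\OO_p^{\oplus d}$, and $W/W_2$ and $W_1/W'$ are the point $\tau$. It is the blow-up of the variety of pairs $(W_1,W')$ along the smooth locus where $z$ kills $W/W'$. So it is smooth and irreducible. Define
\[
Z_r=\{(W',W_1,W_2,U,\sigma)\ \mid\ \dim U=r,\ \sigma V\subset W',\ \sigma U\subset zW_2\}.
\]
Since $zW_2\subset W'$, this is a vector bundle over the product of $\mathfrak F$ with a Grassmannian. The left side of \eqref{R1} has correspondence $Z_{d-1}$. The left side of \eqref{R3} has correspondence $Z_1$, with $d=1$. Both satisfy the hypotheses of Lemma \ref{criterion}.

For the right side of \eqref{R1}, put $m=a-d$. Choose bases adapted to the quotient $K_d$ and the subsheaf $K_{d-1}$. Then $\QQ$ and $\QQ/K_{d-1}$ are presented by
\[
\begin{pmatrix}zA_1&zA_2\\zA_3&A_4\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}A_1&zA_2\\A_3&A_4\end{pmatrix},
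\]
where the $A_i$ are arbitrary and $A_4$ is $m\times m$. A quotient of $\QQ/K_{d-1}$ at $\tau$ is a nonzero covector $(u_1,u_2)$, up to scale, with
\[
u_1A_1(\tau)+u_2A_3(\tau)=0,\qquad\tau u_1A_2(\tau)+u_2A_4(\tau)=0.
\]
The first equation eliminates some entries of $A_1$ or $A_3$. Where $u_2\ne0$, the second eliminates entries of $A_4$. Where $u_1\ne0$, the second has the form $vN=0$, where $v=(\tau,u_2)\in\C^{m+1}$ and $N$ is a generic $(m+1)\times m$ matrix. This is a reduced and irreducible complete intersection, on which $\tau$ is not identically zero. It is the birational image of the homogeneous vector bundle $\{(\ell,v,N)\mid v\in\ell,\ \ell N=0\}$ over $\PP^m$. That bundle is completely reducible, so the image has rational singularities by \cite{Ke}.

The right side of \eqref{R3} parametrizes a line $U$, lattices $W'\subset W_1\subset W$, and a map $\sigma:V\to W'$ with $\sigma U\subset zW$. The last condition says that $\sigma U$ is killed by
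\[
W'/zW'\to W_1/zW,
\]
a map from rank $a$ to rank $a-1$. This map is surjective unless $z$ kills $W/W'$. Near such a point we may take
\[
W_1=\langle z\epsilon_1,\epsilon_2,\dotsc,\epsilon_a\rangle,\qquad W'=\langle z\epsilon_1-c\epsilon_2,\ (z-\tau)\epsilon_2,\ \epsilon_3,\dotsc,\epsilon_a\rangle,
\]
for a basis $\epsilon_i$ of $W$, where $c$ and $\tau$ are local coordinates. The condition then consists of $a-2$ linear equations and one equation $c\alpha+\tau\alpha'=0$, where $\alpha$ and $\alpha'$ are free entries of $\sigma$. This is an ordinary double point, which is irreducible and rational. Lemma \ref{criterion} now proves \eqref{R1} and \eqref{R3}.

\subsection{Relations \eqref{R2} and \eqref{R4}}
Transposing $\sigma$ and dualizing the lattices exchanges subsheaves with quotients. This turns the equations for \eqref{R4} into those just considered for \eqref{R3}, where the ranks of $V$ and $W$ played no role. It turns the equations for \eqref{R2} into those for \eqref{R1}, with the sizes $d$ and $d-1$ interchanged. The only fact about sizes used there was that $A_4$ is square, and this still holds. So the same arguments apply.

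\subsection{Relation \eqref{R5}}
The case of three points is the case $d=1$, with the position of $s''$ added to the base. The two sides of the relation are transposes of each other, so it is enough to examine
\[
(K_d,s,s')\to(s,K_d,s')\to(s,s',K_d)\to(s',s,K_d).
\]
Let $N\subset\QQ$ be the $(d+1)$-dimensional subsheaf in which the middle exchange takes place. On the middle correspondence, $z$ acts on $N$ as $g\,v\otimes u$, where $g$ is a scalar, $v$ spans the subsheaf $s'$, and $\ker u$ is the subsheaf $K_d$. Put $h=u(v)$, so that $s'$ has position $gh$. A lift $\epsilon$ of a generator of $s=\QQ/N$ satisfies $z\epsilon=\tau\epsilon+\xi$ with $\xi\in N$. By Lemma \ref{versal}, the parameters $g$, $[u]$, $[v]$, $\tau$ and $\xi$ are independent.

The first exchange blows up the ideal $(\tau,\ \xi\bmod v)$. On this blow-up we can write $\tau=r\tau_0$ and $\xi=cv+r\xi_0$, where $[\tau_0:\xi_0]\in\PP^d$ and $\xi_0$ lies in a complement of $v$. The last exchange adds a point $[\alpha:\alpha']\in\PP^1$ subject to $\alpha(\tau-gh)=\alpha'u(\xi)$. So the fiber product is the hypersurface
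\[
h\,(\alpha g+\alpha'c)=r\,(\alpha\tau_0-\alpha'u(\xi_0))
\]
in a smooth variety. Where $h\ne0$ it is smooth and irreducible, and the supports are generically distinct. Near $h=0$, the functions $h$ and $\alpha g+\alpha'c$ are part of a system of coordinates. The right side does not involve $g$ or $c$, and does not vanish identically on $h=0$. After a change of coordinates, the equation becomes $hh'=f$, where $f\ne0$ depends only on the remaining coordinates. This hypersurface has no component in $h=0$. It is a deformation of a surface $hh'=x^j$, so it has rational singularities by \cite{Elk}. Lemma \ref{criterion} applies.

\subsection{The triangle \eqref{R6}}
The fiber product $Z$ for $\pi^*\rho_*$ parametrizes a subsheaf $s\subset\QQ$ at $z=0$ and a quotient $s'$ of $\QQ$ at $z=\tau$. Choose bases so that these correspond to the first column and the first row of $\sigma$. The conditions on the entries other than $\sigma_{11}$ are independent and linear. For the corner entry, we have $\sigma_{11}=zh(z)$ and $\tau h(\tau)=0$. So $Z$ has the expected dimension, and it is the union of two smooth components which meet transversally.

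The component $h(\tau)=0$ is the locus where the composite $s\to\QQ\to s'$ vanishes. It is the correspondence for $\rho_*\pi^*$. The component $\tau=0$ is the correspondence for $\varphi_0$. On the second component, the composite is a section of $L_s^{-1}\otimes L_{s'}$ which cuts out the intersection. We obtain an exact sequence
\[
0\to\OO_{\{\tau=0\}}\otimes L_s\otimes L_{s'}^{-1}\to\OO_Z\to\OO_{\{h(\tau)=0\}}\to0.
\]
Its first term is the kernel of $\varphi$, which proves \eqref{R6}.\qed

\end{document}
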